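\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\SQ}{\mathsf Q}
\newcommand{\SC}{\mathsf C}
\newcommand{\sfp}{\mathsf p}
\newcommand{\bn}{\mathbf n}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\HL}{H^{\rm L}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Li}{Li}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\begin{center}
{\large\bf Complete spectrum of the Liouville and Volterra models\\ on a lattice and its continuum limit}
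\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We diagonalize the Hamiltonians of the quantum lattice Liouville and Volterra models for all couplings $\gamma\in(0,\pi)$ and all even lengths $M\ge4$. The Liouville Hamiltonian is shown to be unitarily equivalent to the sum of two Volterra Hamiltonians with the zero mode momentum restricted to a half--line. For the Volterra model we prove completeness of the Bethe ansatz: every eigenvalue of the Q--operator has only real simple zeros in the physical strip, and counting these zeros between the zeros of the transfer--matrix gives a bijection between eigenstates and Fock occupation numbers. Finally, we prove that the rescaled Liouville Hamiltonian converges, in the norm resolvent sense, to the Hamiltonian of Liouville conformal field theory plus that of a decoupled free boson.
\end{abstract}

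{\small\tableofcontents}

\section{Introduction: motivation and outline of main results}

A lattice regularization of a quantum field theory is a Hamiltonian acting on the Hilbert space of a chain of $M$ sites. If the regularization is {\em integrable}, one hopes to list all its eigenstates, to express their energies, and to recover the spectrum of the field theory as $M\to\infty$. For the Liouville model this programme goes back to Faddeev and Takhtajan \cite{FTa}. An L--matrix was found in \cite{FTi}. A local quantum Hamiltonian $\HL$ was obtained by Bytsko \cite{B} from a fundamental R--operator for $GL_q(2)$, along with the Hamiltonian of the Volterra model of \cite{V}. The continuum limit of $\HL$ was examined in \cite{B} at the classical level only.

These models differ essentially from compact spin chains. The Hilbert space of a site is $L^2(\R)$, there is no pseudovacuum, the relevant solutions of the Baxter equation are not polynomials, and completeness cannot be checked by counting dimensions.

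The following was known. Q--operators and Baxter equations for this family of models appear in \cite{FKV,BT1,BT2}, and unitarity of the separation of variables for the lattice sinh--Gordon model was proved in \cite{DKM}. Faddeev and Kashaev \cite{FK} found the spectrum of the discrete Liouville evolution operator, which determines the conformal weights modulo integers. The bulk free energy of the Faddeev--Volkov model, whose transfer--matrix is the Q--operator of the Volterra model, was computed in \cite{BMS} by the inversion relation method. Extending the ground state results of \cite{Z2,L}, Teschner \cite{T} derived nonlinear integral equations for the sinh--Gordon model in which the zeros of the Q--function play the role of Bethe roots. He conjectured that the solutions with {\em real} roots, labelled by Fock quantum numbers, are complete. Bytsko and Teschner \cite{BT2} outlined the parallel theory for the Liouville and Volterra (lattice KdV) models, including a B\"acklund transformation between them and the continuum limit. To our knowledge, the reality of the roots, the classification of the states, and the convergence of the spectrum have not been proved for these lattice models.

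We prove all three statements for the Liouville and Volterra chains of even length $M=2N\ge4$. In Section~2 we show that $\HL$ is unitarily equivalent to the sum of two Volterra Hamiltonians (Theorem~\ref{Back}). In Section~3 we derive the properties of the Q--operator that we need. In Section~4 we show that all Bethe roots are real (Theorem~\ref{Osc}) and that the numbers of roots between consecutive zeros of the transfer--matrix eigenvalue take each value $\bn\in\Z_{\ge0}^{N-1}$ exactly once (Theorem~\ref{Compl}). This is the counterpart of Teschner's conjecture for these chains. In Section~5 we show that the {\em entire} low energy spectrum of the Volterra model is
\[
 E_\bn(p)=Me_b+\frac{2\pi\theta_0}{M}\Bigl(p_+^2+p_-^2+\sum_{j=1}^{N-1}\min(j,N{-}j)\,n_j-\frac1{12}\Bigr)+O(M^{-3+\ep}),
\]
where $p_\pm$ are the two central elements and $e_b$, $\theta_0$ are explicit constants (Theorem~\ref{CFT}). The continuum limit of $\HL$ follows (Theorem~\ref{Liou}). Besides the spectrum of Liouville theory it contains a free boson, which is not seen in the classical limit of~\cite{B}.

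The decisive step is Theorem~\ref{Osc}. We count zeros by the argument principle, as in the Hermite--Biehler theorem, both for the Baxter equation and for its modular dual, and find that no room is left for complex roots. Special functions and two technical proofs are collected in the Appendix.

\section{The Liouville and Volterra models on a lattice}

Throughout, $\gamma=\pi b^2$ with $0<b<1$ (our $b$ is $\omega$ of \cite{B}), and
\[
 \eta=\tfrac12(b^{-1}+b),\qquad \eta'=\tfrac12(b^{-1}-b),\qquad \theta_0=\frac{\pi b}{2\eta}\in\bigl(0,\tfrac\pi2\bigr).
\]
The quantum dilogarithm $\vp$ and the functions $h$, $F$, $S_b$, $D_\tau$, $\Lambda$ are defined in Appendix~\ref{ApA}. We call an operator {\em affine} if it is a real linear combination of canonical variables and the unit. The functions $\vp$, $h$, $F$ of affine operators preserve the Schwartz space $\CS$, and identities between unbounded operators are understood on $\CS$.

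\subsection{The Hamiltonians}

Let $[\Pi_n,\Phi_m]=-i\delta_{nm}$ on $L^2(\R^M)$, where $n,m\in\Z/M\Z$. For $\kappa>0$ put
\[
 u_n=e^{\sqrt{\gamma/2}\,\Pi_n},\qquad v_n=e^{-\sqrt{2\gamma}\,\Phi_n},\qquad a_n=u_n^{1/2}(1+\kappa^2v_n^2)u_n^{1/2}.
\]
Up to the factor $\gamma$ and an additive constant, the Liouville Hamiltonian of \cite[Section~3.5]{B} is
\begin{equation}\label{HL}
 \HL=\sum_{n=1}^M\Bigl(\log(a_{n+1}v_n+v_{n+1}u_n^{-1})+\log(v_{n+1}a_n+u_{n+1}^{-1}v_n)-\log(v_nv_{n+1})\Bigr).
\end{equation}
As in \cite{B}, sums of Weyl pairs are the self--adjoint operators given by \eqref{weyl}. Define affine operators $y_j$, $j\in\Z/2M\Z$, by
\[
 2\pi b\,y_{2n}=2\log(\kappa v_n),\qquad 2\pi b\,y_{2n+1}=\log(u_nu_{n+1})+\log(\kappa^2v_nv_{n+1}).
\]
Their only nontrivial commutators are $[y_{2n},y_{2n\pm1}]=\frac1{2\pi i}$.

\begin{lem}\label{Ell}
If $x,y$ are affine and $[x,y]=\frac1{2\pi i}$, then
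\begin{equation}\label{ell}
 \ell(x,y)\equiv\vp(x)\,h(x-y)\,\vp(x)^{-1}+\tfrac12F(x)=\vp(y)^{-1}h(x-y)\,\vp(y)+\tfrac12F(y).
\end{equation}
Furthermore, $\HL=\sum_n\bigl(\ell(y_{2n+2},y_{2n+1})+\ell(y_{2n},y_{2n+1})\bigr)$.
\end{lem}

\begin{proof}
Since $F=-ib\,(\log\vp)'$, we have
\begin{equation}\label{conj}
 \vp(x)\,y\,\vp(x)^{-1}=y+\frac{F(x)}{2\pi b},\qquad \vp(y)^{-1}x\,\vp(y)=x+\frac{F(y)}{2\pi b}.
\end{equation}
In particular, $\vp(x-y)$ conjugates $2\pi by$ to $\pi b(x+y)+h(x-y)$. The pentagon identity reads $\vp(x)\vp(x-y)=\vp(y)^{-1}\vp(x-y)\vp(y)$. Conjugating $2\pi by$ by its two sides, we obtain \eqref{ell}.

By \eqref{weyl}, the first logarithm in \eqref{HL} is obtained by conjugating
\[
 \log(u_{n+1}v_n+v_{n+1}u_n^{-1})=\tfrac12\log(u_{n+1}u_n^{-1})+\tfrac12\log(v_nv_{n+1})+h(y_{2n+2}-y_{2n+1})
\]
by $\vp(y_{2n+2})$. This replaces the last term with $\ell(y_{2n+2},y_{2n+1})$. The second logarithm is obtained by exchanging the sites $n$ and $n+1$, and the affine terms in \eqref{HL} cancel.
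\end{proof}

\begin{defn}
For $p=(p_+,p_-)\in\R^2$, let $\CH_p$ be the space of functions on $\R^N$ that satisfy
\[
 \psi(x_1+a,\dots,x_N+a)=e^{2\pi i(p_++p_-)a}\,\psi(x)
\]
and are square integrable modulo these translations. Set $x_{n+N}=x_n+p_+-p_-$. The Volterra Hamiltonian on $\CH_p$ is
\[
 H_p=\sum_{n=1}^Mh(s_n),\qquad s_{2n-1}=\frac1{2\pi i}\frac{\partial}{\partial x_n},\qquad s_{2n}=x_{n+1}-x_n .
\]
\end{defn}

The spaces $\CH_p$ carry the irreducible representations of the cyclic relations $[s_{n+1},s_n]=\frac1{2\pi i}$, with $p_+=\frac12\sum s_n$ and $p_-=-\frac12\sum(-1)^ns_n$. Since $h'$ and $h''$ are bounded, Nelson's commutator theorem \cite[Theorem~X.37]{RS}, applied with a harmonic oscillator, shows that any finite sum of operators $h(s)$ with affine $s$ is essentially self--adjoint on $\CS$. Since $h(s)>\pi b|s|$, the resolvent of $H_p$ is compact.

The operators $s^+_n=y_{2n+2}-y_{2n+1}$ and $s^-_{1-n}=y_{2n}-y_{2n+1}$ form two commuting copies of the cyclic relations, and $\sum h(s_n^+)$ is the Volterra Hamiltonian of \cite{B}. The two copies have the same central elements,
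\[
 \sfp_+=-\frac1{\sqrt{8\pi}}\sum_n\Pi_n,\qquad \sfp_-=-\frac1{\sqrt{2\pi}}\sum_n(-1)^n\Phi_n .
\]
By the Stone--von Neumann theorem, $L^2(\R^M)=\int^\oplus\CH_p\otimes\CH_p\,d^2p$ and
\begin{equation}\label{H0}
 H^0\equiv\sum_n\bigl(h(s_n^+)+h(s_n^-)\bigr)=\int_{\R^2}^\oplus(H_p\otimes1+1\otimes H_p)\,d^2p .
\end{equation}

\subsection{B\"acklund transformation}

\begin{thm}\label{Back}
The operator $\HL$ is essentially self--adjoint on $\CS$. It is unitarily equivalent to the restriction of $H^0$ to the subspace $\CH_-$ on which $\sfp_+<0$.
\end{thm}

\begin{proof}
The intertwiner will be a wave operator for the discrete Liouville evolution of \cite{FKV}. For even $j+r$ define affine operators $y_{j,r}$ by $y_{2n,0}=y_{2n}$, $y_{2n+1,-1}=y_{2n+1}$, and the discrete wave equation
\begin{equation}\label{wave}
 y_{j,r+1}-y_{j\mp1,r}=y_{j\pm1,r}-y_{j,r-1}.
\end{equation}
By induction, the only nontrivial commutators within two adjacent rows are $[y_{j\pm1,r},y_{j,r-1}]=\frac1{2\pi i}$. For every $r$ the differences \eqref{wave} are the same $2M$ operators $s_n^\pm$. Summing them along $M$ steps of either diagonal gives $2\sfp_+$, so that
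\begin{equation}\label{per}
 y_{j,r+2M}=y_{j,r}+4\sfp_+ .
\end{equation}
Put
\[
 K_r=\sum_{j,\pm}\ell(y_{j\pm1,r},y_{j,r-1}),\qquad W_r=\prod_j\vp(y_{j,r}),\qquad \Omega_r=W_0W_1\cdots W_{r-1}.
\]
Then $K_0=\HL$. Using the first form of $\ell$ in \eqref{ell}, then \eqref{wave}, and then the second form, we get
\[
 W_r^{-1}\ell(y_{j\pm1,r},y_{j,r-1})\,W_r=\ell(y_{j,r+1},y_{j\mp1,r})+\tfrac12F(y_{j\pm1,r})-\tfrac12F(y_{j\mp1,r}).
\]
Hence $W_r^{-1}K_rW_r=K_{r+1}$ and $\HL\Omega_r=\Omega_rK_r$. Let $\CS_-\subset\CS$ consist of the vectors whose $\sfp_+$--support is a compact subset of $(-\infty,0)$. It is a core for $H^0$ on $\CH_-$.

\begin{lem}\label{Wave}
The strong limit $\Omega=\lim_{\nu\to\infty}\Omega_{2M\nu}$ exists on $\CH_-$ and maps $\CH_-$ onto $L^2(\R^M)$. For $\psi\in\CS_-$ we have $K_{2M\nu}\psi\to H^0\psi$.
\end{lem}

This lemma is proved in Appendix~\ref{ApB}. It shows that the closure of $\HL$ extends $\Omega H^0\Omega^{-1}$. The latter operator is self--adjoint, so the two coincide.
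\end{proof}

\section{Q--operator for the Volterra model}

The constructions of this section are known in closely related settings \cite{BT1,BT2,BMS}. We derive them in the form and with the estimates that we need.

\subsection{Definition and relation to the Hamiltonian}

For $|\im z|<\eta$ put $\tau=\frac12(\eta+iz)$ and $\tau'=\frac12(\eta-iz)$. Define on $\CH_p$
\[
 \bigl(\SQ(z)\psi\bigr)(x)=\int_{\R^N}\prod_{n=1}^ND_{\tau'}(x_n-y_n)\,D_\tau(x_{n+1}-y_n)\;\psi(y)\,dy,
\]
and $(\SC\psi)(x)=\psi(x_2,\dots,x_{N+1})$. The unitary operator $\SC$ commutes with $\SQ(z)$, and $\SC^N=e^{2\pi i(p_+^2-p_-^2)}$.

\begin{propn}\label{Qop}
The operators $\SQ(z)$ are compact, commute with each other, and satisfy $\SQ(z)^*=\SC^{-1}\SQ(\bar z)$. In closed substrips,
\begin{equation}\label{bound}
 \|\SQ(z)\|\le C(1+|z|)^Ne^{-\pi\eta N|\re z|}.
\end{equation}
Their joint eigenvectors span $\CH_p$. Each of them is an eigenvector of $\SC$ and $H_p$, and the eigenvalues $\lambda(z)$ of $\SQ(z)$ and $E$ of $H_p$ are related by
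\begin{equation}\label{reg}
 S_b(2\tau)^{-N}\lambda(z)=1-\frac{2\tau}bE+o(\tau),\qquad \tau\downarrow0 .
\end{equation}
\end{propn}

\begin{proof}
The kernel decays exponentially in all differences of its arguments, so $\SQ(z)$ is Hilbert--Schmidt. The formula for the adjoint is read off the kernel, and \eqref{bound} follows from \eqref{modD} and the Schur test.

The kernel of $\SQ(z_1)\SQ(z_2)$ is the product over $n$ of the integrals
\[
 X_{12}=\int D_{\tau_1'}(x_n-w)D_{\tau_1}(x_{n+1}-w)D_{\tau_2'}(w-y_n)D_{\tau_2}(w-y_{n-1})\,dw .
\]
For $0<\tau_2<\tau_1<\eta$, two applications of \eqref{str} give $X_{12}D_{\tau_1-\tau_2}(x_n-y_{n-1})=X_{21}D_{\tau_1-\tau_2}(x_{n+1}-y_n)$. The extra factors cancel in the product, and commutativity follows by analyticity.

By \eqref{four}, the positive function $D_{\tau'}(x_n-y_n)/S_b(2\tau)$ is the kernel of $D_\tau(s_{2n-1})$. As $\tau\downarrow0$ it is an approximate identity with uniformly exponential tails. Moreover, $D_\tau(s)=1-\frac{2\tau}bh(s)+O(\tau^2(1+s^2))$. Therefore
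\[
 S_b(2\tau)^{-N}\SQ(z)\psi=\psi-\tfrac{2\tau}bH_p\psi+o(\tau)\qquad\text{for }\psi\in\CS .
\]
In particular, the commuting normal operators $\SQ(z)$ have no common kernel, so $\CH_p$ is a sum of their finite--dimensional joint eigenspaces. On each of them $\SC$ is a scalar, by the formula for the adjoint. Pairing the last expansion with a joint eigenvector and using essential self--adjointness of $H_p$ completes the proof.
\end{proof}

From now on an {\em eigenvector} means a joint eigenvector of the $\SQ(z)$. If $c$ is the corresponding eigenvalue of $\SC$, then $q(z)=c^{-1/2}\lambda(z)$ is real on the real axis.

\subsection{Baxter equations and the quantum Wronskian}

For $\beta=b^{\pm1}$ put
\[
 G_\beta(z)=\bigl(-2i\cosh\pi\beta(z+\tfrac{i\beta}2)\bigr)^Nq(z+i\beta),\qquad G_\beta^*(z)=\overline{G_\beta(\bar z)} .
\]
For real $\rho\neq0$ let $g_\rho(z)=\sin(2\pi|\rho|z)/\sqrt{\sinh(2\pi b\rho)\sinh(2\pi\rho/b)}$, and let $g_0(z)=z$.

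\begin{propn}\label{Bax}
The function $q$ is meromorphic in $\mathbb C$. Its poles with $|\im z|<\eta+b^{-1}$ are among the points $\pm i(\eta+jb)$, $j\ge0$, and have order at most $N$. For both $\beta=b$ and $\beta=b^{-1}$,
\begin{equation}\label{bax}
 t_\beta(z)\,q(z)=G_\beta(z)+G_\beta^*(z),
\end{equation}
where $e^{\pi\beta Nz}t_\beta(z)$ is a polynomial of degree $N$ in $e^{2\pi\beta z}$ with constant term $2\cosh2\pi\beta p_-$ and leading coefficient $(-1)^N2\cosh2\pi\beta p_+$. Furthermore,
\begin{equation}\label{wr}
 q(z+i\eta)\,q(z-i\eta)-q(z+i\eta')\,q(z-i\eta')=\bigl(4\sinh(\pi bz)\sinh(\pi z/b)\bigr)^{-N}.
\end{equation}
There are signs $\epsilon_\pm$, real numbers $x_\pm$, and $\ep>0$ such that, in every horizontal strip,
\begin{equation}\label{as}
 e^{\pm\pi\eta Nz}q(z)=\epsilon_\pm\, g_{p_\pm}(z-x_\pm)+O(e^{-\ep|z|}),\qquad \re z\to\pm\infty .
\end{equation}
\end{propn}

\begin{proof}
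{\em Step 1: Eq.~\eqref{bax} for $\beta=b$.} We use a variant of the method of \cite{PG}. Let
\[
 \bigl(\mathsf t(z)\psi\bigr)(x)=\sum_{\delta\in\{\pm1\}^N}\ \prod_{n=1}^N2\delta_n\sinh\pi b(x_{n+1}-x_n+i\delta_{n+1}\tau-i\delta_n\tau')\ \psi\bigl(x+\tfrac{ib}2\delta\bigr).
\]
For real $z$ the kernel of $\SQ(z)$ is holomorphic for $|\im x_n|<\eta/2$, and $\eta>b$. So $\mathsf t(z)$ can be applied to this kernel and to any eigenvector $\psi$. Put
\[
 c_n^\pm=2\cosh\pi b(x_n-y_{n-1}\pm i\tau),\qquad d_n^\pm=2\cosh\pi b(x_n-y_n\pm i\tau'),
\]
and let $A_n^\pm$, $B_n^\pm$ be the hyperbolic tangents of the same arguments. Let $K$ be the kernel of $\SQ(z)$ with both $\tau$ and $\tau'$ increased by $b/2$. By \eqref{shift}, the shifted kernel equals $K\prod c_n^{-\delta_n}d_n^{-\delta_n}$. The $n$--th factor in $\mathsf t(z)$ equals $\frac12\delta_nc_{n+1}^{\delta_{n+1}}d_n^{\delta_n}(A_{n+1}^{\delta_{n+1}}-B_n^{\delta_n})$. Thus the kernel of $\mathsf t(z)\SQ(z)$ is
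\[
 2^{-N}K\prod_nc_n^+c_n^-d_n^+d_n^-\ \sum_\delta\prod_n\delta_n\bigl(A_{n+1}^{\delta_{n+1}}-B_n^{\delta_n}\bigr).
\]
A monomial in the $A$'s and $B$'s survives the summation only if it contains every index $n$. Hence the sum is $\prod(A_n^+-A_n^-)+\prod(B_n^--B_n^+)$, and the kernel is
\[
 (2i\sin2\pi b\tau)^NK\prod_n d_n^+d_n^-+(-2i\sin2\pi b\tau')^NK\prod_n c_n^+c_n^- .
\]
By \eqref{shift}, $K\prod d_n^+d_n^-$ and $K\prod c_n^+c_n^-$ are the kernels of $\SQ(z-ib)$ and $\SQ(z+ib)$. We obtain \eqref{bax} with $t_b(z)=(\mathsf t(z)\psi)(x)/\psi(x)$, where $x$ is any point with $\psi(x)\ne0$. A factor in $\mathsf t(z)$ depends on $z$ only if $\delta_n=\delta_{n+1}$. So $t_b$ has the stated form, its extreme coefficients coming from the two constant $\delta$'s. Iteration of \eqref{bax} gives the meromorphic continuation and the poles.

{\em Step 2: asymptotics.} We treat $\re z\to+\infty$; the other end is the same. Fix $\eta_1\in(b,\eta)$ and put $g(z)=\frac12(1+\operatorname{erf}z)\,e^{\pi\eta Nz}q(z)$. By \eqref{bound} and Step~1,
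\[
 r(z)\equiv g(z+ib)+g(z-ib)-2\cosh(2\pi bp_+)\,g(z)=O(e^{-\pi b|z|}),\qquad |\im z|\le\eta_1-b .
\]
The transform $\hat g(\xi)=\int g(x)e^{-2\pi i\xi x}dx$ is defined for $\im\xi<0$ and continues as $\hat r(\xi)/(2\cosh2\pi b\xi-2\cosh2\pi bp_+)$ to $|\im\xi|<b/2$. There it has poles only at $\pm p_+$ and decays like $e^{-2\pi\eta_1|\xi|}$. Shifting the contour in the inversion formula, we see that, for $|\im z|<\eta_1$, the function $g$ is a combination of $e^{\pm2\pi ip_+z}$ (of $1$ and $z$ if $p_+=0$) up to an exponentially small error. Eq.~\eqref{bax} extends this to all horizontal strips. For $p=0$, all bounds here are locally uniform in $b$ and in the coefficients of $t_b$.

{\em Step 3: Eq.~\eqref{wr}.} Here we follow an idea of \cite{S}. Denote the left side by $W(z)$. Both $q(z)$ and $q(z+i/b)$ solve \eqref{bax} for $\beta=b$. Eliminating $t_b$, we find that
\[
 \bigl(4\sinh(\pi bz)\sinh(\pi z/b)\bigr)^NW(z)
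\]
is $ib$--periodic. It has no poles for $|\im z|\le b/2$ and grows at most polynomially, so it is a constant. At $z=0$ it equals $1$, by \eqref{reg} and $S_b(iz)\sim1/(2\pi iz)$. Substituting the result of Step~2 in \eqref{wr} and using that $q$ is real, we obtain the normalization in \eqref{as}.

{\em Step 4: Eq.~\eqref{bax} for $\beta=b^{-1}$.} Define $t_\beta$ by \eqref{bax}. The elimination of Step~3, read backwards with $b$ and $b^{-1}$ exchanged, turns \eqref{wr} into $t_\beta(z+ib)=(-1)^Nt_\beta(z)$. The function $G_\beta$ is holomorphic for $|\im z|<\eta$, since the zeros of the cosine cancel the poles of $q$. If $t_\beta$ had a pole, it would have poles at $z_0$ and $z_0+ib$ with $-b\le\im z_0\le0$, and then $q(z_0)=q(z_0+ib)=0$. This is impossible, because \eqref{wr} at the point $z+i\eta$ says that
\[
 (-1)^NG_\beta(z+ib)\,q(z)-G_\beta(z)\,q(z+ib)
\]
is a nonzero multiple of $\sinh^{-N}\pi b(z+i\eta)$. So $t_\beta$ is entire, and \eqref{as} determines its degree and extreme coefficients.
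\end{proof}

\section{Bethe ansatz and its completeness}

\subsection{Reality of the Bethe roots}

We call a real point $\alpha$ near $\pm\infty$ {\em extremal} if $g'_{p_\pm}(\alpha-x_\pm)=0$. If $p_\pm=0$, all points near $\pm\infty$ are called extremal. By \eqref{as}, the argument of $e^{\pm\pi\eta Nz}q(z)$ varies by $o(1)$ on vertical segments of bounded length through extremal points $\alpha\to\pm\infty$. Since $2\eta\beta=1+\beta^2$, it follows that $\arg G_\beta(\alpha)\in\pi\Z+o(1)$.

\begin{thm}\label{Osc}
For every eigenvector, all zeros of $q$ in the strip $|\im z|<b^{-1}$ are real, $t_b$ has $N$ real zeros, and all real zeros of $t_b\,q$ are simple. The function $G_b$ has no real zeros, and $\arg G_b$ decreases by exactly $\pi$ from each real zero of $t_b\,q$ to the next.
\end{thm}

\begin{proof}
Let $\beta=b^{\pm1}$ and take extremal points $\alpha\ll0\ll\alpha'$. Let $m_\beta$ be the number of zeros of $q$ with $\alpha<\re z<\alpha'$ and $|\im z|<\beta$, and let $m\le m_\beta$ be the number of real ones, both with multiplicities. Let $l$ be the number of $j\ge0$ with $\eta+jb<\beta$. Then $q$ has at most $2Nl$ poles in this rectangle, and $\cosh\pi\beta z$ has exactly $l$ zeros with $0<\im z<\beta/2$.

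We apply the argument principle to $q$. The two horizontal sides contribute equally because $q$ is real, and each vertical side contributes $-2\pi\eta\beta N+o(1)$. Hence, along $[\alpha,\alpha']+i(\beta-0)$, the argument of $q$ decreases by at least
\[
 \pi(m_\beta-2Nl)+\pi N(1+\beta^2)+o(1).
\]
Along $[\alpha,\alpha']+i(\frac\beta2-0)$, the argument of $\cosh\pi\beta z$ increases by $\pi\beta^2-2\pi l+o(1)$. Therefore, along $[\alpha,\alpha']-i0$, the argument of $G_\beta$ decreases by at least $\pi(m_\beta+N)+o(1)$.

Suppose that $G_\beta$ has $\mu$ zeros on $[\alpha,\alpha']$. Write $G_\beta=PG$, where $P$ is the monic real polynomial with these zeros. Along $[\alpha,\alpha']-i0$ the argument of $P$ increases by $\pi\mu$. So $\arg G$ decreases on $[\alpha,\alpha']$ by at least $\pi(m_\beta+N+\mu)+o(1)$, and it starts and ends near $\pi\Z$. Thus $\re G$ has at least $m_\beta+N+\mu$ {\em distinct} zeros in this interval. On the other hand, $2P\re G=t_\beta\,q$ has there at most $N+m$ zeros counted {\em with multiplicities}.

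It follows that $\mu=0$, that $m_\beta=m$, and that $t_\beta\,q$ has exactly $N+m$ zeros in the interval, all simple. Moreover, $\arg G_\beta$ takes $N+m$ consecutive values from $\frac\pi2+\pi\Z$, each exactly once.
\end{proof}

Notice that $b<\eta<b^{-1}$. The Baxter equation alone would therefore control only a part of the physical strip $|\im z|\le\eta$. The theorem permits a labelling of states similar to that of Heine--Stieltjes polynomials.

\begin{defn}
Let $z_1<\dots<z_N$ be the real zeros of $t_b$. The {\em label} of the eigenvector is $\bn=(n_1,\dots,n_{N-1})$, where $n_j$ is the number of zeros of $q$ in $(z_j,z_{j+1})$.
\end{defn}

\subsection{Bethe ansatz equations}

We pass to the rapidity $\vt=\pi z/2\eta$ and put $Q(\vt)=q(z)/\Lambda(z)^N$. This function is holomorphic near the closed strip $|\im\vt|\le\frac\pi2$, and its asymptotics is the right side of \eqref{as}. Its zeros $\vt_a$ in this strip will be called {\em roots}. They are finite in number if $p=0$. For real $x$, let $k(x)$ be the number of the $z_j$ whose rapidity is less than $x$, and let $k_a=k(\vt_a)$. Thus $n_j$ is the number of roots with $k_a=j$. Define
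\begin{gather*}
 \chi(x)=2\arctan e^x,\qquad \phi(x)=\arctan\frac{\sin\theta_0}{\sinh x},\quad\phi(0)=0,\qquad B(x)=\log\frac{\cosh x-\sin\theta_0}{\cosh x+\sin\theta_0},\\
 A(x)=\frac{B'(x)}{4\pi},\qquad \sigma(x)=\frac1\pi\,\frac{\sin\theta_0\cosh x}{\sinh^2x+\sin^2\theta_0}.
\end{gather*}
Here $\sigma$ is an even probability density, while $\phi$, $A$, $\sigma'$ are odd and $O(e^{-|x|})$. The following equations are the Volterra analogues of those in \cite{T}; see also \cite{BT2}.

\begin{propn}\label{TBA}
For every eigenvector, the function $Y(x)=|Q(x+\frac{i\pi}2)|^2-1$ is nonnegative. With $L=\log(1+Y)$ and $e_b$ given by \eqref{eb}, we have
\begin{align}
 Q(\vt)&=\pm\prod_{\vt_a\le0}\tanh\frac{\vt-\vt_a}2\prod_{\vt_a>0}\tanh\frac{\vt_a-\vt}2\ \exp\int\frac{L(x)\,dx}{2\pi\cosh(\vt-x)},\label{fact}\\
 \log Y(x)&=M\log\Bigl|\tanh\frac x2\Bigr|+\sum_aB(x-\vt_a)+(\sigma*L)(x),\label{tba}\\
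 \pi k_a&=N\chi(\vt_a)-\sum_{a'}\phi(\vt_a-\vt_{a'})+(A*L)(\vt_a),\label{bethe}\\
 E&=Me_b+\theta_0\Bigl(\sum_a\frac1{\cosh\vt_a}-\int\frac{\cosh x}{\sinh^2x}\,L(x)\,\frac{dx}{2\pi}\Bigr).\label{energy}
\end{align}
If $x\in\R$ is not a root, the increment $\omega(x)$ of $\arg Q$ along $[x,x+i\theta_0]$ satisfies
\begin{equation}\label{count}
 \omega(x)=\sum_a\phi(x-\vt_a)-(A*L)(x),\qquad |N\chi(x)-\omega(x)-\pi k(x)|\le\tfrac\pi2 .
\end{equation}
\end{propn}

\begin{proof}
Eqs.~\eqref{wr} and \eqref{Lam2} give
\begin{equation}\label{YQ}
 Y(x)=\tanh^M\!\tfrac x2\;\bigl|Q(x+\tfrac{i\pi}2-i\theta_0)\bigr|^2\ge0 .
\end{equation}
The function $Q(\vt)/(\vt+i\pi)$ is bounded in the strip, so $Q$ has a canonical factorization. As $Q$ is holomorphic across the boundary, its singular factor is $\exp(-c_+e^\vt-c_-e^{-\vt})$, and \eqref{as} at extremal points forces $c_\pm=0$. Together with Theorem~\ref{Osc} this proves \eqref{fact}, and hence the formula for $\omega$. Inserting \eqref{fact} in \eqref{YQ} gives \eqref{tba}. Inserting \eqref{fact} and \eqref{Lam1} in \eqref{reg} gives \eqref{energy}. Differentiation at $\vt=\frac{i\pi}2$ is legitimate because $L(x)=O(x^M)$ at $0$.

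By \eqref{Lam3}, $N\chi-\omega$ coincides with $-\arg G_b$ modulo $\pi$. It is $o(1)$ at extremal points near $-\infty$, and it is continuous except for a jump by $-\pi$ at each root. Theorem~\ref{Osc} now shows that $N\chi-\omega-\pi k$ stays in $[-\frac\pi2,\frac\pi2]$, and that its left and right limits at a root are $\frac\pi2$ and $-\frac\pi2$. Averaging these two limits, we obtain \eqref{bethe}.
\end{proof}

\subsection{Completeness}

\begin{thm}\label{Compl}
Let $0<b<1$ and $p\in\R^2$. For every $\bn\in\Z_{\ge0}^{N-1}$ there is an eigenvector with label $\bn$, and it is unique up to a factor. These vectors form an orthogonal basis of $\CH_p$.
\end{thm}

We will deform the model to a harmonic chain. Identify $\CH_p$ with $\CH_0$ by the unitary map that shifts $s_{2n-1}$ by $(p_++p_-)/N$ and $s_{2n}$ by $(p_+-p_-)/N$. Then $\hat\SQ(\vt)=\SQ(z)/\Lambda(z)^N$ is norm continuous in $(b,p,\vt)$. The next lemma is proved in Appendix~\ref{ApC}.

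\begin{lem}\label{Gauss}
For $p=0$, the family $\hat\SQ(\vt)$, $|\im\vt|<\frac\pi2$, extends norm continuously to $b=0$, locally uniformly in $\vt$. The limit operators are diagonal in an orthonormal basis $e_\bn$, $\bn\in\Z_{\ge0}^{N-1}$, with eigenvalues
\[
 C(\vt)\prod_{j=1}^{N-1}\Bigl(e^{-i\pi j/N}\tanh\frac{\vt-\xi_j}2\Bigr)^{n_j},
\]
where $\chi(\xi_j)=\pi j/N$ and $C(\vt)$ has no zeros.
\end{lem}

\begin{lem}\label{Stab}
Let the parameters $(b_r,p_r)$ tend to $(b,p)$, and let corresponding unit eigenvectors $\psi_r$ converge to $\psi$.\\
i) If $0<b<1$, then $\psi$ is an eigenvector, and for large $r$ the vectors $\psi_r$ and $\psi$ have the same label. If all $p_r=0$, they also have the same total number of roots.\\
ii) If $b=0$ and all $p_r=0$, then $\psi$ is proportional to some $e_\bn$, and $\psi_r$ has label $\bn$ for large $r$.
\end{lem}

\begin{proof}
In both cases $\psi$ is a joint eigenvector of the limit family, and the eigenvalues converge locally uniformly.

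$i)$ By \eqref{bax}, the functions $t_b$ converge too. The first claim follows from Theorem~\ref{Osc} and Hurwitz's theorem. For $p=0$, the uniformity noted in Step~2 above keeps all roots in a bounded interval, which gives the second claim.

$ii)$ The eigenvalues in Lemma~\ref{Gauss} are distinct functions, so $\psi$ is proportional to some $e_\bn$. Choose $X$ with $N\chi(-X)<\frac\pi2$. Since $\theta_0\to0$, we have $\omega(\pm X)\to0$, and \eqref{count} gives $k(-X)=0$ and $k(X)=N$ for large $r$. So only roots in $[-X,X]$ contribute to the label. They form clusters, the $j$--th of which consists of $n_j$ roots tending to $\xi_j$.

Divide $Q$ by the factors $\tanh\frac12(\vt-\vt_a)$ of the $j$--th cluster. The logarithmic derivative of the quotient stays bounded near $\xi_j$, so the quotient contributes $o(1)$ to $\omega$. For a root in this cluster, \eqref{bethe} therefore reads
\[
 \pi k_a=\pi j-\sum_{a'\ \text{in the cluster}}\phi(\vt_a-\vt_{a'})+o(1).
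\]
Since $\phi(x)$ has the sign of $x$, we get $k_a\ge j$ for the leftmost root of the cluster and $k_a\le j$ for the rightmost one. But $k$ is nondecreasing, so $k_a=j$ throughout the cluster.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Compl}]
Suppose that a finite rank projection commutes with the Q--operators and depends continuously on the parameters. Orthonormal eigenbases of its range converge along subsequences. By Lemma~\ref{Stab}, the multiset of labels in its range is then locally constant.

Let first $p=0$. For an eigenvector with at most $\nu$ roots, \eqref{fact} and $L\ge0$ give
\[
 |Q(\tfrac{i\pi}4)|\ge\tan^\nu\tfrac\pi8 ,
\]
uniformly in $b$. Let $d(\bn,\nu)$ be the dimension of the span of the eigenvectors with label $\bn$ and at most $\nu$ roots. Given $b_0\in[0,1)$, choose $0<\ep<\tan^\nu\frac\pi8$ which is not an eigenvalue of $|\hat\SQ(\frac{i\pi}4)|$ at $b_0$. The spectral projection of this operator for $(\ep,\infty)$ has finite rank, is continuous near $b_0$, and its range contains all the eigenvectors counted by $d(\bn,\nu)$.

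Taking $b_0>0$, we see from Lemma~\ref{Stab} that $d(\bn,\nu)$ does not depend on $b\in(0,1)$. Taking $b_0=0$, we see that $d(\bn,\nu)\le1$ for all $\nu$. If $\ep$ is so small that $e_\bn$ lies in the range, then the label $\bn$ occurs for some $b>0$. Hence $d(\bn,\nu)=1$ for large $\nu$. This proves the theorem for $p=0$.

For general $p$ consider $H_{sp}$, $0\le s\le1$. As $h'$ is holomorphic and bounded in a strip, $H_{sp}-H_0$ is a bounded holomorphic family. By \cite[Theorem~VII.3.9]{K}, a self--adjoint holomorphic family with constant domain and compact resolvent has a complete orthonormal system of eigenvectors which, together with the eigenvalues, are holomorphic on the whole interval. Grouping identical eigenvalue branches, we get continuous finite rank projections whose sum is the identity for every $s$. For all but countably many $s$ they are spectral projections of $H_{sp}$, so they commute with the Q--operators for all $s$. The multiset of labels at $s=1$ is therefore the same as at $s=0$.
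\end{proof}

We denote by $E_\bn(p)$ the energy of the eigenvector with label $\bn$.

\section{Continuum limit}

In this section $b$ is fixed and constants may depend on it.

\subsection{A priori bound and sum rules}

\begin{lem}\label{Apr}
For large $M$, uniformly in $p$ and $\bn$,
\[
 L(x)\le C+\sqrt{|x|},\qquad Y(x)\le Ce^{\sqrt{|x|}}\tanh^M\tfrac x2 .
\]
\end{lem}

\begin{proof}
Put $f(x)=\sqrt{|x|}$. The function $\sigma*f-f$ is bounded, and at infinity it is asymptotic to a negative multiple of $|x|^{-3/2}$. So, for some $c>0$ and all large $M$,
\[
 M\log|\tanh\tfrac x2|+\sigma*f-f\le-c\,(1+|x|)^{-3/2}.
\]
By \eqref{as}, $L$ grows at most logarithmically, so $L-f$ attains its maximum at some $x_*$. We may assume $L(x_*)>0$. Use $\log Y=L+\log(1-e^{-L})$ and $B<0$ in \eqref{tba} at $x_*$. This gives $\log(1-e^{-L(x_*)})\le-c(1+|x_*|)^{-3/2}$, whence $L(x_*)\le C+\frac32\log(1+|x_*|)$. Thus the maximum of $L-f$ is bounded. The second inequality follows from the first and \eqref{tba}.
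\end{proof}

The next lemma is an exact finite $M$ version of the dilogarithm trick \cite{Z1}. For intervals $I$, $I'$ put
\begin{multline*}
 \CF(I,I')=-\sum_{\vt_a\in I,\ \vt_{a'}\in I'}\phi(\vt_a-\vt_{a'})+\sum_{\vt_a\in I}\int_{I'}A(\vt_a-x)L(x)\,dx\\
 +\sum_{\vt_a\in I'}\int_IA(x-\vt_a)L(x)\,dx+\frac1{4\pi}\int_Idx\int_{I'}dx'\,L(x)\,\sigma'(x-x')\,L(x').
\end{multline*}
This expression is biadditive and antisymmetric. If $X$ is not a root, let
\[
 J(X)=\CF\bigl((-\infty,X),(X,\infty)\bigr)+\tfrac1{4\pi}\Li_2\bigl(-Y(X)\bigr).
\]

\begin{lem}\label{Sum}
For every eigenvector,
\begin{align}
 N\sum_{\vt_a<X}\chi(\vt_a)+\frac N{2\pi}\int_{-\infty}^X\frac{L\,dx}{\sinh x}+J(X)&=\pi\Bigl(p_-^2-\frac1{24}+\sum_{\vt_a<X}k_a\Bigr),\label{sum1}\\
 N\sum_{\vt_a>X}\chi(-\vt_a)-\frac N{2\pi}\int_X^\infty\frac{L\,dx}{\sinh x}+J(X)&=\pi\Bigl(p_+^2-\frac1{24}+\sum_{\vt_a>X}(N-k_a)\Bigr).\label{sum2}
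\end{align}
\end{lem}

\begin{proof}
Let $I=(X,X')$. Differentiate \eqref{tba}, multiply by $L/4\pi$, integrate over $I$, and add the equations \eqref{bethe} for all $\vt_a\in I$. Since $d\Li_2(-Y)=-L\,d\log Y$ and $\CF(I,I)=0$, we obtain
\begin{equation}\label{flux}
 J(X')-J(X)+\sum_{\vt_a\in I}\bigl(N\chi(\vt_a)-\pi k_a\bigr)+\frac N{2\pi}\int_I\frac{L\,dx}{\sinh x}=0 .
\end{equation}
So the limits $J(\pm\infty)$ exist, and it remains to show that they equal $\pi(p_\pm^2-\frac1{24})$.

Suppose that $p_\pm=0$. Then near $\pm\infty$ there are no roots, $L=2\log|x|+O(1)$, and $L'=O(1/x)$. Hence $\CF((-\infty,X),(X,\infty))=\frac1{8\pi}L(X)^2+o(1)$, whereas $\Li_2(-Y)=-\frac12L^2-\frac{\pi^2}6+o(1)$. Thus $J(\pm\infty)=-\frac\pi{24}\equiv j(0)$.

Suppose that $p_\pm\ne0$. We may regard $J(X)$ as a translation covariant functional of $Q$. By \eqref{as}, its value on the periodic function $g_{p_\pm}(2\eta\vt/\pi)$, at any $X$ which is not a zero of it, equals $J(\pm\infty)$. So $J(\pm\infty)=j(p_\pm)$ with one and the same function $j$, which is continuous for $\rho\ne0$ by dominated convergence. As $\rho\to0$, we have $g_\rho\to g_0$ with the bound $|g_\rho(z)|\le C(1+|z|)$ in the strip. Therefore $j(\rho)$ tends to the value of $J(X)$ on $g_0$, for any $X>0$. Letting $X\to\infty$, we see that $j$ is continuous at $0$ too.

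Finally, \eqref{fact} gives
\[
 \arg Q(\tfrac{i\pi}2)\equiv\sum_{\vt_a\le0}\chi(\vt_a)-\sum_{\vt_a>0}\chi(-\vt_a)+\int\frac{L\,dx}{2\pi\sinh x}\pmod\pi .
\]
On the other hand, $Q(\frac{i\pi}2)=c^{-1/2}$ by \eqref{reg} and \eqref{Lam1}, and $c^N=e^{2\pi i(p_+^2-p_-^2)}$. Eq.~\eqref{flux} for $I=\R$ now shows that $j(p_+)-j(p_-)\equiv\pi(p_+^2-p_-^2)$ modulo $\pi$ for all $p$. By continuity, $j(\rho)=j(0)+\pi\rho^2$.
\end{proof}

\subsection{Conformal spectrum}

Put
\[
 \CE=\frac M{2\pi\theta_0}\bigl(E_\bn(p)-Me_b\bigr),\qquad \CE_0=p_+^2+p_-^2+\|\bn\|-\frac1{12},\qquad \|\bn\|=\sum_{j=1}^{N-1}\min(j,N-j)\,n_j .
\]

\begin{thm}\label{CFT}
For all $R,\ep>0$ there is $C$ such that, for all large even $M$ and all $p$, $\bn$ with $\min(\CE,\CE_0)\le R$,
\[
 |\CE-\CE_0|\le CM^{-2+\ep}.
\]
\end{thm}

\begin{proof}
We may assume $\ep<1$. Put $\delta=M^{-1+\ep/3}$ and $S=\sum_ae^{-|\vt_a|}$. By Lemma~\ref{Apr}, $Y(x)/x^2$ is smaller than any power of $1/M$ for $|x|\le(1-\frac\ep6)\log M$. Using $L\le C+\sqrt{|x|}$ elsewhere, we get
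\begin{equation}\label{est}
 \int\frac{\cosh x}{\sinh^2x}\,L\,dx=O(\delta),\qquad \int\frac{e^{-|x|}}{\sinh^2x}\,L\,dx=O(\delta^3).
\end{equation}
The first term of $\CF$ contributes nonnegatively to $J(X)$. Hence, for $|X|\le1$,
\begin{equation}\label{estJ}
 -C\delta(S+\delta)\le J(X)\le C(S+\delta)^2,\qquad |\omega(X)|\le C(S+\delta).
\end{equation}

We claim that $S=O(\delta)$. If $\CE\le R$, this follows from \eqref{energy} and \eqref{est}. Suppose instead that $\CE_0\le R$. Let $X$ be the mean rapidity of $z_1,\dots,z_N$, moved slightly if it is a root. The extreme coefficients of $t_b$ show that $X=O(1/M)$. All roots with $k_a=0$ lie to the left of $X$, all roots with $k_a=N$ lie to the right, and the number of the remaining roots is bounded. So the right sides of \eqref{sum1} and \eqref{sum2} are $O(N)$. Adding these equations and using \eqref{est} and \eqref{estJ}, we get $S=O(1)$. Then \eqref{count} gives $k(X)=\frac N2+O(1)$. Since $\|\bn\|$ is bounded and $k$ is monotone, the right sides of \eqref{sum1} and \eqref{sum2} are in fact $O(1)$. Adding them again, we get $S=O(\delta)$.

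In particular, $0$ is not a root. Add \eqref{sum1} and \eqref{sum2} for $X=0$ and compare with \eqref{energy}. We have $1/\cosh x=\chi(-|x|)+O(e^{-3|x|})$ and $\cosh x-|\sinh x|=e^{-|x|}$. Therefore
\[
 \CE=p_+^2+p_-^2+l-\tfrac1{12}+O(\delta^2+M\delta^3),\qquad l=\sum_{\vt_a<0}k_a+\sum_{\vt_a>0}(N-k_a).
\]
By \eqref{count}, $k(0)=\frac N2+O(1)$. By hypothesis, at least one of the numbers $l$ and $\|\bn\|$ is bounded. Hence they coincide for large $M$.
\end{proof}

Let $\mathcal P$ be the set of partitions. On $\CH_\infty=L^2(\R_-\times\R)\otimes\ell^2(\mathcal P^4)$ consider the multiplication operator
\begin{equation}\label{Hinf}
 H_\infty=\Bigl(2p_+^2+|\lambda|+|\bar\lambda|-\frac1{12}\Bigr)+\Bigl(2p_-^2+|\mu|+|\bar\mu|-\frac1{12}\Bigr).
\end{equation}

\begin{thm}\label{Liou}
The Hamiltonian $\HL$ is unitarily equivalent to multiplication by $E_\bn(p)+E_{\bar\bn}(p)$ on $L^2(\R_-\times\R)\otimes\ell^2(\Z_{\ge0}^{N-1}\times\Z_{\ge0}^{N-1})$. There are isometries $V_M\colon L^2(\R^M)\to\CH_\infty$ such that, for every continuous function $f$ vanishing at infinity,
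\[
 \Bigl\|V_M\,f\Bigl(\frac M{2\pi\theta_0}(\HL-2Me_b)\Bigr)V_M^*-f(H_\infty)\Bigr\|\to0\qquad\text{as } M=2N\to\infty .
\]
\end{thm}

\begin{proof}
The first assertion combines Theorems~\ref{Back} and~\ref{Compl} with \eqref{H0}. To define $V_M$, assign to $\bn$ the partitions $\lambda$ and $\mu$ in which the part $j$ has multiplicity $n_{N-j}$ (for $j<\frac N2$) and $n_j$ (for $j\le\frac N2$), respectively. Do the same for $\bar\bn$. Then $\|\bn\|=|\lambda|+|\mu|$, and $H_\infty\ge\frac N2-1$ on the orthogonal complement of the range of $V_M$. By Theorem~\ref{CFT}, $\CE$ is uniformly bounded below, and $\CE-\CE_0\to0$ uniformly wherever either of the two is bounded. This gives the convergence.
\end{proof}

\begin{rem}
The first bracket in \eqref{Hinf} is the Hamiltonian $L_0+\bar L_0-\frac c{12}$ of Liouville theory \cite{CT,GKRV}, with $c=1+24\eta^2$ and primary weights $\eta^2+p_+^2$, each occurring once. The second bracket is the Hamiltonian of a free massless boson. Its zero mode momentum is the staggered sum $\sum(-1)^n\Phi_n$, up to a factor. The classical limit in \cite{B} assumes slowly varying fields and so does not detect this boson.
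\end{rem}

\section{Conclusion}

For the Liouville and Volterra chains of even length, we have classified all states, shown that each of them is described by real Bethe roots, and determined the continuum limit of the spectrum. Some questions are not settled here. Every eigenvector solves \eqref{tba}--\eqref{bethe}, but we have not shown that this system has no further solutions. Theorem~\ref{Liou} concerns the Hamiltonian only, and the convergence of correlation functions and of the reflection amplitude considered in \cite{BT2} requires other arguments. Chains of odd length and the lattice sinh--Gordon model are also not covered. The proof of Theorem~\ref{Osc} uses only the two Baxter equations and the poles and asymptotics of their solution, so we expect it to be useful for these models as well.

\appendix
\section{Appendix}

\subsection{Special functions}\label{ApA}

Put $\varpi(t)=\sinh(bt)\sinh(t/b)$. The quantum dilogarithm
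\[
 \vp(x)=\exp\int_{\R+i0}\frac{e^{-2ixt}\,dt}{4t\,\varpi(t)}
\]
has modulus one on $\R$. It satisfies the pentagon identity $\vp(x)\vp(y)=\vp(y)\vp(x+y)\vp(x)$ for $[x,y]=\frac1{2\pi i}$ \cite{W,FKV}. If $U$, $V$ is a positive Weyl pair with $UV=e^{2i\gamma}VU$, and $2\pi bs=\log V-\log U$, then (see \cite{W} and \cite[Appendix]{B})
\begin{equation}\label{weyl}
 U+V=\vp(s)\,U\,\vp(s)^{-1}.
\end{equation}
We put
\[
 F(x)=-ib\,(\log\vp)'(x)=h(x)+\pi bx,\qquad h(x)=b\int_0^\infty\Bigl(\frac1{t^2}-\frac{\cos2xt}{\varpi(t)}\Bigr)dt .
\]
Shifting the contour shows that $\vp-1$, $F$, and their derivatives are $O(e^{2\pi bx})$ as $x\to-\infty$. The function $t/\sinh t$ has a positive Fourier transform, so $h''>0$. Hence $F$ is positive and increasing, and $h(x)>\pi b|x|$.

The double sine function and the Faddeev--Volkov weight are
\begin{gather*}
 \log S_b(z)=\int_0^\infty\Bigl(\frac{\sinh2(\eta-z)t}{2\varpi(t)}-\frac{\eta-z}t\Bigr)\frac{dt}t,\\
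 D_\tau(x)=S_b(\eta-\tau+ix)\,S_b(\eta-\tau-ix)=\exp\int_0^\infty\Bigl(\frac{\sinh2\tau t\,\cos2xt}{\varpi(t)}-\frac{2\tau}t\Bigr)\frac{dt}t .
\end{gather*}
We use the following standard facts; see, e.g., \cite{BT1,BMS}. One has $S_b(z+b^{\pm1})=2\sin(\pi b^{\pm1}z)S_b(z)$, $S_b(z)S_b(2\eta-z)=1$, and $S_b(z)\sim1/(2\pi z)$ at $0$. For $0<\re\tau<\eta$, the function $D_\tau(x)$ is holomorphic in $|\im x|<\eta-\re\tau$ and is $O(e^{-2\pi|x|\re\tau})$ in closed substrips. Furthermore,
\begin{gather}
 \frac{D_\tau(x\pm\frac{ib}2)}{D_{\tau+b/2}(x)}=2\cosh\pi b(x\mp i\tau),\qquad \frac{D_{\tau-b/2}(x)}{D_{\tau+b/2}(x)}=\prod_\pm2\cosh\pi b(x\pm i\tau),\label{shift}\\
 |D_{\tau+i\alpha}(x)|^2=D_\tau(x+\alpha)\,D_\tau(x-\alpha)\le Ce^{-4\pi\tau\max(|x|,|\alpha|)}\qquad(\tau,\alpha,x\text{ real}),\label{modD}\\
 \int D_\tau(x)\,e^{2\pi ixy}dx=\frac{D_{\eta-\tau}(y)}{S_b(2\tau)}.\label{four}
\end{gather}
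For $0<\tau_i<\eta$ with $\tau_1+\tau_2+\tau_3=2\eta$, the star--triangle relation holds (indices modulo~3):
\begin{equation}\label{str}
 \int\prod_{i=1}^3D_{\tau_i}(x_i-w)\,dw=\prod_{i=1}^3\frac{D_{\eta-\tau_i}(x_{i+1}-x_{i+2})}{S_b(2\tau_i)} .
\end{equation}

Finally, define for $|\im z|<\eta$
\begin{equation}\label{eb}
\begin{gathered}
 \log\Lambda(z)=\frac12\int_0^\infty\Bigl(\frac{\tanh2\eta t\,\cos2zt}{\varpi(t)}-\frac{2\eta}t\Bigr)\frac{dt}t,\\
 e_b=\frac b2\int_0^\infty\Bigl(\frac1{t^2}-\frac1{\varpi(t)\cosh2\eta t}\Bigr)dt .
\end{gathered}
\end{equation}
Subtracting the integral for $S_b$, we find for $2\tau=\eta+iz$
\begin{equation}\label{Lam1}
 \log\frac{\Lambda(z)}{S_b(2\tau)}=\frac12\int_0^\infty\Bigl(\frac{\sinh4\tau t}{\varpi(t)\cosh2\eta t}-\frac{4\tau}t\Bigr)\frac{dt}t=-\frac{4\tau}b\,e_b+O(\tau^3).
\end{equation}
Thus, near the strip $|\im z|\le\eta$, the even function $\Lambda$ has no zeros, and its only singularities are simple poles at $\pm i\eta$. A contour shift shows that $e^{\pm\pi\eta z}\Lambda(z)\to1$ there, exponentially fast, as $\re z\to\pm\infty$. For real $x$,
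\begin{gather}
 |\Lambda(x+i\eta)|^{-2}=4\sinh(\pi bx)\sinh(\pi x/b),\qquad \Bigl|\frac{\Lambda(x+i\eta')}{\Lambda(x+i\eta)}\Bigr|=\Bigl|\tanh\frac{\pi x}{4\eta}\Bigr|,\label{Lam2}\\
 \arg\bigl(\cosh\pi b(x+\tfrac{ib}2)\,\Lambda(x+ib)\bigr)=\tfrac\pi2-\chi\bigl(\tfrac{\pi x}{2\eta}\bigr).\label{Lam3}
\end{gather}
The first identity holds because \eqref{Lam1} is imaginary for $z=x+i\eta$. The logarithm of the ratio in \eqref{Lam2} and the argument in \eqref{Lam3} reduce, respectively, to the elementary integrals
\[
 -\int_0^\infty\tanh2\eta t\,\cos2xt\,\frac{dt}t,\qquad -\int_0^\infty\frac{\sin2xt}{\cosh2\eta t}\,\frac{dt}t .
\]

\subsection{Proof of Lemma~\ref{Wave}}\label{ApB}

We combine a monotonicity argument with the method of Enss \cite{E}. Put $y=y_0$ and $P=\sfp_+$. We have $[P,y_{j,r}]=\frac1{2\pi i}$, while $\sfp_-$ commutes with all $y_{j,r}$. Write $L^2(\R^M)=L^2(dy)\otimes L^2(dp_-)\otimes\mathcal K$, where $P$ acts in the first factor and the canonical variables of $\mathcal K$ are linear combinations of the $s_n^\pm$. Each $y_{j,r}$ is the sum of $y$, a multiple of $P$, and an affine operator in $\sfp_-$ and $\mathcal K$. Let $U_0=e^{-4\pi iP^2}$ and $U=U_0\Omega_{2M}^{-1}$. By \eqref{per},
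\[
 \Omega_{2M\nu}=U^{-\nu}U_0^\nu,\qquad K_{2M\nu}=U_0^{-\nu}K_0U_0^\nu .
\]

{\em Existence.} Let $f\in C_c^\infty(-\infty,0)$, $0\le f\le1$. Let $\Pi$ be the product of the spectral projections of $\sfp_-$ and of the harmonic oscillator in $\mathcal K$ for some bounded intervals. Put $T_\pm=f(\pm P)\,1_{y<-R}\,\Pi$. For fixed $w=y_{j,r}$, nonstationary phase for the free particle evolution $U_0$ gives $\ep>0$ such that
\[
 \|1_{w>-\ep(R+\nu)}\,U_0^{\pm\nu}\,T_\pm\|=O\bigl((R+\nu)^{-\infty}\bigr),\qquad \nu\ge0 .
\]
The same bound, with $R=0$, holds for $U_0^\nu\psi$ with $\psi\in\CS_-$. The functions $\vp-1$, $\vp'$, $F$ are $O(e^{2\pi bw})$ at $-\infty$ and grow at most linearly. Hence $\sum_\nu\|(U-U_0)U_0^\nu\psi\|<\infty$, so that $\Omega$ exists. Since $U_0$ commutes with the $s^\pm_n$, we also get $K_{2M\nu}\psi\to H^0\psi$. In the same way, as $R\to\infty$,
\begin{equation}\label{enss}
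 \|(\Omega-1)T_+\|\to0,\qquad \sup_{\nu\ge0}\|1_{y>-\ep R}\,U^{-\nu}T_-\|\to0 .
\end{equation}

{\em Escape to infinity.} Let $\psi\in\CS$ be a unit vector and let $\langle\cdot\rangle_r$ denote expectation in $\psi_r=\Omega_r^{-1}\psi$. Then $\langle K_r\rangle_r$ does not depend on $r$. From $h(s)\ge-\pi bs$ and \eqref{conj} we get $\ell(x,y)\ge-\pi b(x-y)$, so that $K_r\ge-4\pi bP$. Thus $\langle P\rangle_r$ is bounded below. But \eqref{conj} also gives
\[
 \langle P\rangle_{r+1}=\langle P\rangle_r-\frac1{2\pi b}\sum_j\langle F(y_{j,r})\rangle_r .
\]
Hence $\langle F(y_{j,r})\rangle_r\to0$, that is, $y_{j,r}\to-\infty$ in probability. Consequently $\|\psi_{r+1}-\psi_r\|\to0$. For $\psi^{(\nu)}=U^\nu\psi=U_0^\nu\psi_{2M\nu}$ and all $R$ and $n$ we obtain
\[
 1_{y>-R}\,\psi^{(\nu)}\to0,\qquad (U-U_0)\psi^{(\nu)}\to0,\qquad (\vp(y_{2n})-1)\psi^{(\nu)}\to0 .
\]
The first relation shows that $U^\nu\to0$ weakly, so $U$ has no eigenvectors. The second shows that $\|g(U_0)\psi^{(\nu)}\|\to\|g(U)\psi\|$ for continuous $g$. So the asymptotic mass of $\psi^{(\nu)}$ in a small neighbourhood of $P=0$ is small. The third relation, conservation of $K_0$, and $h(s)>\pi b|s|$ show that the distributions of the $s_n^\pm$ in the states $\psi^{(\nu)}$ are tight. By the Weyl relations, the same holds for their linear combinations. Given $\delta>0$, the Kolmogorov--Riesz criterion in $\mathcal K$ therefore allows us to choose $f$ and $\Pi$ so that, for every $R$,
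\[
 \limsup_{\nu\to\infty}\|(1-T_+-T_-)\psi^{(\nu)}\|\le\delta .
\]

{\em Completeness.} Suppose that a unit vector $\zeta$ is orthogonal to the range of $\Omega$. Then so is $U^\nu\zeta$, because $U\Omega=\Omega U_0$. Writing $\langle\zeta,\psi\rangle=\langle U^\nu\zeta,\psi^{(\nu)}\rangle$, we get
\[
 |\langle\zeta,\psi\rangle|\le\delta+\|(\Omega-1)T_+\|+\sup_\nu\|1_{y>-\ep R}\,U^{-\nu}T_-\|+\|1_{y\le-\ep R}\,\zeta\| .
\]
Let $R\to\infty$ using \eqref{enss}, and then let $\delta\to0$. We find that $\zeta$ is orthogonal to $\CS$, a contradiction. \qed

\subsection{Proof of Lemma~\ref{Gauss}}\label{ApC}

Put $\theta=\frac\pi2+i\vt$, so that $\tau=\eta\theta/\pi$. The kernel of $\hat\SQ(\vt)$ is $c_b(\vt)^N$ times a product of the normalized weights $D_\tau(\cdot)/D_\tau(0)$ and $D_{\tau'}(\cdot)/D_{\tau'}(0)$, where $c_b=D_\tau(0)D_{\tau'}(0)/\Lambda(z)$. Let $f(t)=\cos(2\vt t/\pi)/\cosh t$ and $\mathcal L(t)=\coth t-1/t$. The integral representations give
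\[
 \log c_b(\vt)=\int_0^\infty\Bigl(\mathcal L\bigl(\tfrac{bt}\eta\bigr)+\mathcal L\bigl(\tfrac t{b\eta}\bigr)\Bigr)\bigl(f(t)-\tfrac12f(2t)\bigr)\frac{dt}t ,
\]
because $\int_0^\infty(f(t)-\frac12f(2t)-\frac12)\,t^{-2}dt=0$ by scaling. By dominated convergence, $c_b$ tends to a holomorphic function $c_0$ without zeros. Next,
\[
 -\partial_x^2\log D_\tau(x)=4\int_0^\infty\frac{b^2t}{\sinh b^2t}\,\frac{\sinh2b\tau t}{\sinh t}\,\cos(2bxt)\,dt\ \longrightarrow\ 2\pi\tan\frac\theta2 ,
\]
locally uniformly in $x$ and $\vt$. For real $\tau$ and small $b$ the integral is positive, being the Fourier transform of a product of two functions with positive Fourier transforms. By \eqref{modD}, $\log|D_\tau|$ is then even and concave for complex $\tau$ as well. Since $\re\tan\frac\theta2>0$, the normalized weights are dominated by $Ce^{-c|x|}$. Thus $\hat\SQ(\vt)$ converges in the Hilbert--Schmidt norm to the operator with kernel
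\[
 c_0^N\exp\Bigl(-\pi\sum_n\bigl(\cot\tfrac\theta2\,(x_n-y_n)^2+\tan\tfrac\theta2\,(x_{n+1}-y_n)^2\bigr)\Bigr).
\]
For real $\theta$ the exponent is $-\frac{2\pi}{\sin\theta}(|x|^2+|y|^2-2\langle x,\mathsf By\rangle)$, where $\mathsf B$ is a circulant matrix. With $\chi_j=\pi j/N$, its eigenvalues on the nonconstant modes are
\[
 e^{-i\chi_j}(\cos\chi_j+i\cos\theta\sin\chi_j)=\frac{2\zeta_j}{1+|\zeta_j|^2},\qquad \zeta_j=e^{-i\chi_j}\tanh\frac{\vt-\xi_j}2 .
\]
By Mehler's formula, the limit operator is $C(\vt)$ times the second quantization of $\operatorname{diag}(\zeta_j)$, where
\[
 C(\vt)=c_0(\vt)^N\prod_{j=0}^{N-1}\Bigl(\frac2{\cosh\vt}+2\sin\chi_j\Bigr)^{-1/2}.
\]
In terms of the Fourier modes $\hat x_j$, the Fock vacuum is $\exp(-2\pi\sum_j\sin\chi_j\,|\hat x_j|^2)$, which does not depend on $\theta$. We take for $e_\bn$ the corresponding Fock basis and continue analytically in $\vt$. The function $C$ has no zeros because $\re\cosh\vt>0$ in the strip. \qed

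\end{document}
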